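# Simple lattices from Singer quadrangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Non-arithmetic uniform lattices on irreducible Euclidean buildings of dimension at least two are conjectured to be virtually simple. This has been verified on five buildings, all found by computer search. We prove it for almost all of the $\widetilde C_2$-lattices obtained by Essert's commutator construction from the standard Singer group of the Payne-derived quadrangle $\mathscr P(q)$. The result holds in every characteristic, and the simple subgroup is explicit, torsion-free and of index $q^6$. For prime $q\ge13$ it covers all of these lattices except at most two isomorphism types. In particular, there are infinitely many quasi-isometry classes of torsion-free simple CAT(0) groups with property (T).

## 1. Introduction

### Background

Essert [E] used Singer groups of generalized quadrangles to construct uniform lattices on exotic $\widetilde C_2$-buildings. De Winter and Thas [DT] studied the Singer groups of Payne-derived quadrangles with this application in view. The main conjecture about such lattices was stated by Bader, Caprace and Lécureux [BCL] in type $\widetilde A_2$, and in general in [LW, Conjecture B].

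**Conjecture.** *A non-arithmetic uniform lattice on an irreducible Euclidean building of dimension at least 2 is virtually simple.*

The best previous results are the following.

* Bader, Furman and Lécureux [BFL] proved the normal subgroup theorem in type $\widetilde A_2$. Lécureux and Witzel [LW] proved it for all irreducible two-dimensional types. It follows that a lattice is virtually simple as soon as it is not residually finite.
* Titz Mite and Witzel [TW] found non-residually finite lattices on five $\widetilde C_2$-buildings, of thickness 3 and 4. They used a computer search to complete a non-residually finite lattice on a product of trees to a $\widetilde C_2$-lattice.

To my knowledge, these five buildings are the only ones on which the conjecture has been verified. It was open for all of Essert's exotic lattices, and no infinite family of examples was known.

### The lattices

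Throughout, $q=p^h\ge7$ with $p$ prime. Let $S=\mathbb F_q^3$ with multiplication
$$(x,y,z)(x',y',z')=(x+x',\;y+y',\;z+z'+xy'-yx').$$
This is the Heisenberg group for odd $q$ and is elementary abelian for even $q$. Put $J=\mathbb F_q\sqcup\{\infty,\nu\}$ and consider the $q+2$ subgroups
$$S_t=\{(\lambda,\lambda t,0):\lambda\in\mathbb F_q\}\quad(t\in\mathbb F_q),\qquad S_\infty=\{(0,y,0)\},\qquad S_\nu=\{(0,0,z)\}.$$
Let $S'$ be a second copy of $S$. For $\pi\in\operatorname{Sym}(J)$ define
$$\Gamma_\pi=(S*S')\big/\big\langle\!\big\langle\,[S_t,S'_{\pi(t)}]:t\in J\,\big\rangle\!\big\rangle,\qquad K_\pi=\ker(\Gamma_\pi\to S\times S').$$
These are Essert's lattices $\Gamma_1$; see [E] and the last section of [DT]. The group $\Gamma_\pi$ is a uniform lattice on an exotic $\widetilde C_2$-building $X_\pi$. The subgroup $K_\pi$ is torsion-free of index $q^6$.

The group $\mathrm{P\Gamma L}_2(q)$ acts on $J$, naturally on $\mathbb F_q\cup\{\infty\}$ and fixing $\nu$. We call the permutations $\beta\pi^{\pm1}\alpha$, with $\alpha,\beta\in\mathrm{P\Gamma L}_2(q)$, *equivalent* to $\pi$. Equivalent permutations give isomorphic pairs $(\Gamma_\pi,K_\pi)$. Every permutation is equivalent to a *normalized* one, meaning one that preserves $\mathbb F_q$ (see Section 2).

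### Results

**Theorem A.** *For every sufficiently large prime power $q$, the group $K_\pi$ is simple for all but a proportion at most $2^{-q/5}$ of the permutations $\pi\in\operatorname{Sym}(J)$.*

**Theorem B.** *Let $q\ge7$ be prime.*

1. *If $\pi$ is the transposition $(0\ 1)$, then $K_\pi$ is simple.*
2. *If $q\ne11$, then $K_\pi$ is simple for every $\pi$ that is not equivalent to the identity or to the transposition $(\infty\ \nu)$.*

For normalized $\pi$, let $A\le\operatorname{Sym}(\mathbb F_q)$ be the translation group, and put
$$A'=\pi^{-1}A\pi,\qquad L=\langle A,A'\rangle\le\operatorname{Alt}(\mathbb F_q).$$

**Theorem C.** *Let $q\ge7$ be a prime power and let $\pi$ be normalized. If $L=\operatorname{Alt}(\mathbb F_q)$, then $\Gamma_\pi$ is virtually simple. If moreover $q$ is odd, then $K_\pi$ is simple.*

**Corollary D.** *There are infinitely many quasi-isometry classes of torsion-free simple CAT(0) groups with property (T). For every sufficiently large prime power $q$, at least $(q-5)!$ such classes are represented by fundamental groups of non-positively curved 2-complexes with $q^6(q+2)$ triangles.*

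No computer calculation is used. The classification of finite simple groups enters through results quoted in Section 2, which are not needed for Theorem B(1) or the first sentence of Corollary D.

The full conjecture remains open. In particular, we do not decide the case $\pi=\mathrm{id}$, and we do not treat Essert's second family or the non-standard Singer groups of [DT].

### Method

For normalized $\pi$, the group $\Gamma_\pi$ contains a product $P=F_1F_2$ of two commuting subgroups. It also contains many images of an auxiliary lattice $\Lambda^+$ on a product of two trees. In each image, the stabilizer $H\le\Lambda^+$ of a vertex of one tree lies in $P$.

Under our hypotheses $H$ is profinitely dense in $\Lambda^+$. This forces $P$ to have index at most $q^2$ in every finite quotient of $\Gamma_\pi$. The commutation of $F_1$ and $F_2$ then determines all finite quotients.

The use of non-separable tree stabilizers goes back to Wise [W] and Burger–Mozes [BM2]. We use it in the form found by Caprace, Kropholler, Reid and Wesolek [CKRW]. Unlike [TW], we need no subgroup that is already known to be non-residually finite.

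## 2. Preliminaries

### The building

Identify $(x,y,z)\in S$ with the point $(1:x:y:z)$ of the symplectic quadrangle $W(q)$ defined by the form $X_0Y_3-X_3Y_0-X_1Y_2+X_2Y_1$. The elements of $S$ and the left cosets of the $S_t$ are then the points and lines of the Payne derivative $\mathscr P(q)$ at $(0:0:0:1)$.

Glue $q+2$ right isosceles triangles $vv'w_t$ $(t\in J)$ along their common hypotenuse $vv'$. Assign groups as follows:

* $S$, $S'$ and $S_t\times S'_{\pi(t)}$ to the vertices $v$, $v'$ and $w_t$;
* $S_t$ and $S'_{\pi(t)}$ to the edges $vw_t$ and $v'w_t$;
* the trivial group to $vv'$ and to the triangles.

This complex of groups has fundamental group $\Gamma_\pi$. Its links are the incidence graph of $\mathscr P(q)$ and the complete bipartite graph $K_{q,q}$. By [E] it is developable, and its development $X_\pi$ is a thick, locally finite, exotic $\widetilde C_2$-building. Long edges lie in $q+2$ triangles and short edges lie in $q$. The group $\Gamma_\pi$ acts simply transitively on long edges.

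The vertex groups embed in $S\times S'$, so $K_\pi$ acts freely on the CAT(0) space $X_\pi$. Hence $K_\pi$ is torsion-free, and $K_\pi\backslash X_\pi$ is a non-positively curved complex with $q^6(q+2)$ triangles. By Oppenheim [O], $\Gamma_\pi$ and $K_\pi$ have property (T).

### Normalization

Field automorphisms act on $S$, and so do the maps $(\mathbf v,z)\mapsto(g\mathbf v,\det(g)z)$ for $g\in\mathrm{GL}_2(q)$. Together they permute the $S_t$ as $\mathrm{P\Gamma L}_2(q)$. Exchanging $S$ and $S'$ inverts $\pi$. Thus equivalent permutations give isomorphic pairs $(\Gamma_\pi,K_\pi)$.

Given $\pi$, put $j=\pi^{-1}(\nu)$ if $\pi(\nu)\ne\nu$, and $j=\infty$ otherwise. Then $\pi\{\nu,j\}=\{\nu,j'\}$ for some $j'$. Choose $\alpha,\beta\in\mathrm{PGL}_2(q)$, depending only on $j$ and $j'$, with $\alpha(\infty)=j$ and $\beta(j')=\infty$. Then $\beta\pi\alpha$ is normalized.

If $\pi$ is uniformly random, then $\beta\pi\alpha|_{\mathbb F_q}$ is uniformly random in $\operatorname{Sym}(\mathbb F_q)$. To see this, condition on $j$, $\pi(j)$ and $\pi(\nu)$.

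### Quoted results

**(NST)** [LW, Theorem A]. If a group acts faithfully, properly and cocompactly on a thick irreducible two-dimensional Euclidean building, then every non-trivial normal subgroup has finite index.

This applies to all finite-index subgroups of $\Gamma_\pi$. So the *finite residual* of $\Gamma_\pi$, the intersection of its finite-index subgroups, is either trivial or simple of finite index.

**(F)** [BP]; see [BPS, Lemma 5.2]. If a finite simple group is a product $XY$ of proper subgroups with $|X|=|Y|$, then $X$ is isomorphic to $\operatorname{Alt}(5)$, $M_{11}$, $\Omega_7(\ell)$ or $\mathrm{Sp}_2(\ell^2).2$ for a prime power $\ell$.

**(G)** [G]. The non-abelian finite simple groups with a proper subgroup of prime power index $n$ are $\operatorname{Alt}(n)$; $\mathrm{PSL}_d(\ell)$ with $n=(\ell^d-1)/(\ell-1)$; $\mathrm{PSL}_2(11)$ and $M_{11}$ with $n=11$; $M_{23}$ with $n=23$; and $\mathrm{PSU}_4(2)$ with $n=27$. Only $\mathrm{PSL}_2(7)$ has two different such indices, namely $7$ and $8$.

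**(P)** A primitive group of degree $q$ not containing $\operatorname{Alt}(q)$ has order less than $50q^{\sqrt q}$ [M]. There are at most $q^{c_0h}$ conjugacy classes of primitive subgroups of $\operatorname{Sym}(q)$, where $c_0$ is an absolute constant [PS].

We also use the solvability of outer automorphism groups of finite simple groups, and standard properties of the generalized Fitting subgroup $F^*$.

## 3. An auxiliary group acting on a tree

In Sections 3–5, $\pi$ is normalized and $\Omega=\mathbb F_q$. Both $A$ and $A'$ are abelian and act regularly on $\Omega$. Let $u_{st}\in A$ and $u'_{st}\in A'$ be the elements taking $t$ to $s$. Regarding $A$ and $A'$ as disjoint abstract groups, define
$$\Lambda=\big\langle\, A,\ A',\ c_t\ (t\in\Omega)\ \big|\ c_s\,u_{st}\,c_t=u'_{st}\ \ (s,t\in\Omega)\,\big\rangle.$$
Taking $s=t$ gives $c_t^2=1$. Hence
$$u_{st}c_t=c_su'_{st},\qquad u'_{st}c_t=c_su_{st}.\tag{1}$$
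Let $H=\langle A,A'\rangle\le\Lambda$. Let $\Lambda^+$ be the kernel of the map $\Lambda\to\mathbb Z/2$ that kills $H$ and sends every $c_t$ to $1$.

Let $\mathcal T$ be the Cayley tree of the free product of copies of $\mathbb Z/2$ indexed by $\Omega$. Its vertices are the words in $\Omega$ with no two consecutive letters equal. Let $c_t$ act by left multiplication by $t$. On arbitrary words define recursively
$$u_{st}(t\,w)=s\;u'_{st}(w),\qquad u'_{st}(t\,w)=s\;u_{st}(w),$$
with the empty word $\varnothing$ fixed.

These formulas define actions of $A$ and $A'$, because $u_{rs}u_{st}=u_{rt}$ and $u'_{rs}u'_{st}=u'_{rt}$. They respect cancellation, because $u_{st}(ttw)=ss\,u_{st}(w)$ and likewise for $u'_{st}$. They satisfy (1). Thus $\Lambda$ acts on $\mathcal T$, transitively on vertices, and $\Lambda^+$ is the subgroup preserving the bipartition.

By (1), every element of $\Lambda$ has the form $c_{t_1}\cdots c_{t_n}\eta$ with $t_1\cdots t_n$ reduced and $\eta\in H$. Hence $H$ is the stabilizer of $\varnothing$. It acts on the set $\Omega$ of neighbours of $\varnothing$ as $L$.

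Fix any letter $o\in\Omega$. The involution $c=c_o$ flips the edge $e=\{\varnothing,o\}$, and $\Lambda=\langle H,c\rangle$. The pointwise stabilizer of $e$ is $H_e=H\cap cHc$, which has index $q$ in $H$. Finally put
$$N=\ker(\Lambda\to\operatorname{Aut}\mathcal T),\qquad G=H/N.$$

**Lemma 3.1.** *Suppose that $L$ is primitive and $G$ is infinite. Then $H$ and $\Lambda^+$ have the same image in every finite quotient of $\Lambda$.*

*Proof.* We follow the idea of [CKRW]. Write $\operatorname{cl}$ for closure in the profinite topology of $\Lambda$. The closed subgroup $\operatorname{cl}(H_e)$ has finite index in $\operatorname{cl}(H)$. Separating it from finitely many coset representatives gives a finite-index normal subgroup $\Lambda_1\trianglelefteq\Lambda$ with
$$R:=\Lambda_1\cap\operatorname{cl}(H)=\Lambda_1\cap\operatorname{cl}(H_e).$$
The first expression is normalized by $H$ and the second by $c$. So $R\trianglelefteq\Lambda$.

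The subgroup $R\cap H$ has finite index in $H$, so it acts non-trivially on $\mathcal T$. Some element of $R$ therefore fixes a vertex and moves one of its neighbours. By normality and vertex-transitivity, $R\cap H$ induces a non-trivial normal subgroup of $L$. This subgroup is transitive, since $L$ is primitive.

It follows that $\langle R\cap H,\,R\cap cHc\rangle\le\Lambda^+$ is transitive on edges. Hence $\Lambda^+\subseteq RH_e\subseteq\operatorname{cl}(H)$. ∎

## 4. The finite quotients of $\Gamma_\pi$

Put $\delta=1$ for odd $q$ and $\delta=2$ for even $q$. Call $\pi$ *degenerate* if there are $\sigma,\tau\in\operatorname{Aut}(\mathbb F_q)$ and a non-zero polynomial $\Phi\in\mathbb F_q[X,Y]$, of degree at most $\delta$ in each variable, such that
$$\Phi\big(\sigma(t),\tau(\pi(t))\big)=0\qquad\text{for all }t\in\mathbb F_q.$$

**Lemma 4.1.** *If $q$ is odd and $\pi$ is degenerate, then $A'=A$.*

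*Proof.* The permutation $f=\tau\pi\sigma^{-1}$ of $\mathbb F_q$ satisfies a non-trivial identity $(a_1x+a_0)f(x)=b_1x+b_0$. If $a_1\neq0$, the right side vanishes at $x_0=-a_0/a_1$. Then $f$ is constant away from $x_0$, which is impossible. So $a_1=0$, whence $a_0\ne0$ and $f$ is affine. Therefore $\pi|_{\mathbb F_q}$ normalizes $A$. ∎

**Theorem 4.2.** *Suppose that $L$ is primitive and $G$ is infinite. Then every finite quotient of $\Gamma_\pi$ is a $p$-group, and $\Gamma_\pi$ is virtually simple. If $\pi$ is not degenerate, then $K_\pi$ is the finite residual of $\Gamma_\pi$ and is simple.*

*Proof.* Write $\Gamma=\Gamma_\pi$ and $K=K_\pi$. Let $E=S_\infty S_\nu=\{(0,y,z)\}$, and let $E'$ be its copy in $S'$. Put
$$F_1=\langle S_\infty,\,S'_{\pi(\nu)}\rangle,\qquad F_2=\langle S_\nu,\,S'_{\pi(\infty)}\rangle,\qquad P=\langle E,E'\rangle.$$
The groups $E$ and $E'$ are abelian, and $\pi$ preserves $\{\infty,\nu\}$. The defining relations of $\Gamma$ therefore give
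$$[F_1,F_2]=1,\qquad P=F_1F_2.$$

Let $\chi:\Gamma\to S\times S'\to\mathbb F_q^2$ record the two $x$-coordinates. Its kernel $\Gamma_0$ has index $q^2$ and contains $P$.

For $t\in\Omega$ put
$$g_t(\lambda)=(\lambda,\lambda t,0)\in S_t,\qquad g'_t(\mu)=(\mu,\mu\pi(t),0)\in S'_{\pi(t)}.$$
These two elements commute in $\Gamma$. Direct multiplication gives
$$g_s(\lambda)g_t(\lambda)^{-1}=\big(0,\ \lambda(s-t),\ \lambda^2(s-t)\big)\in E.\tag{2}$$
The same formula holds for $g'$, with $\pi(s)-\pi(t)$ in place of $s-t$. In particular, the subgroups $S_t$ with $t\in\Omega$ generate $S$, and likewise for $S'$.

Let $\overline\Gamma$ be any finite quotient of $\Gamma$. Bars denote images in it.

**Step 1: $\overline P=\overline{\Gamma_0}$.**

The automorphism $(x,y,z)\mapsto(-x,-y,z)$ of $S$ preserves every $S_t$. Applied to both $S$ and $S'$, it defines an action of a group $\langle\varepsilon\rangle$ of order 2 on $\Gamma$. This action inverts every $g_t(\lambda)$ and $g'_t(\mu)$. By passing to a larger finite quotient, we may assume in this step that the kernel of $\Gamma\to\overline\Gamma$ is $\varepsilon$-invariant.

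Fix $\lambda,\mu\in\mathbb F_q$, and abbreviate $g_t=g_t(\lambda)$ and $g'_t=g'_t(\mu)$. Define $\theta:\Lambda\to\Gamma\rtimes\langle\varepsilon\rangle$ by
$$\theta(u_{st})=g_sg_t^{-1},\qquad\theta(u'_{st})=g'_s{g'_t}^{-1},\qquad\theta(c_t)=g_tg'_t\varepsilon.$$
By (2), the first two formulas are well-defined homomorphisms $A\to E$ and $A'\to E'$. The remaining relations of $\Lambda$ hold because
$$(g_sg'_s\varepsilon)(g_sg_t^{-1})(g_tg'_t\varepsilon)=g_sg'_s\,g_s^{-1}{g'_t}^{-1}=g'_s{g'_t}^{-1}.$$

We have $\theta(H)\le P$ and $\theta(c_sc_t)=(g_sg'_s)(g_tg'_t)^{-1}$. By Lemma 3.1, the image of the latter element in $\overline\Gamma$ lies in $\overline P$. So the right coset
$$\omega(\lambda,\mu)=\overline P\;\overline{g_t(\lambda)g'_t(\mu)}$$
does not depend on $t\in\Omega$.

For any $t\in\Omega$, we may now use that $t$ to represent the coset. Right multiplication by $g_t(\lambda_1)$ then takes $\omega(\lambda,\mu)$ to $\omega(\lambda+\lambda_1,\mu)$. Right multiplication by $g'_t(\mu_1)$ takes it to $\omega(\lambda,\mu+\mu_1)$. These elements generate $\Gamma$, so $\overline P\,\overline\gamma=\omega(\chi(\gamma))$ for every $\gamma\in\Gamma$. Thus $\overline{\Gamma_0}\le\overline P$.

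**Step 2: for $k=1,2$, the group $\Gamma/\langle\!\langle F_k\rangle\!\rangle$ is nilpotent.**

We work in this quotient and keep the same names for images. One of $S_\infty,S_\nu$ is killed. Since $[S,S]=[S,S_\infty]\le S_\nu$, the image of $S$ is abelian. By (2), and because squares generate $\mathbb F_q$ additively, this image is generated by any two of the $S_t$ with $t\in\Omega$. The same holds for $S'$.

Choose distinct $r,s,t\in\Omega$. The subgroups
$$D_1=\langle S_r,S'_{\pi(s)}\rangle,\qquad D_2=\langle S_s,S'_{\pi(r)}\rangle$$
commute and generate the quotient. So $D_1\cap D_2$ is central.

Given $a\in S_r$ and $b\in S'_{\pi(s)}$, choose $\tilde a\in S_s$ and $\tilde b\in S'_{\pi(r)}$ with $a\tilde a\in S_t$ and $b\tilde b\in S'_{\pi(t)}$. Then
$$1=[a\tilde a,b\tilde b]=[a,b]\,[\tilde a,\tilde b],$$
so $[a,b]\in D_1\cap D_2$. Thus $D_1$ is abelian modulo $D_1\cap D_2$, and by symmetry so is $D_2$. The quotient has nilpotency class at most 2.

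**Step 3: $\overline\Gamma$ is a $p$-group.**

We use that a finite nilpotent group generated by $p$-elements is a $p$-group.

Suppose the claim fails. Then $\overline{\Gamma_0}=\overline{F_1}\,\overline{F_2}$ is not a $p$-group. Let $Y\trianglelefteq\overline{\Gamma_0}$ be maximal such that $W=\overline{\Gamma_0}/Y$ is not a $p$-group. Every non-trivial normal subgroup of $W$ contains $O^p(W)$, the smallest normal subgroup whose quotient is a $p$-group.

The images of $F_1$ and $F_2$ in $W$ are normal, and their intersection is central. If both were non-trivial, then $O^p(W)$ would be central. Then $W$ would be nilpotent, hence a $p$-group. So exactly one $F_k$ dies in $W$. Call this $k$ the *type* of $Y$.

The other $F_l$ maps onto $W$. It is generated by two $p$-groups, and neither can die in $W$. Consequently each of the four subgroups $S_\infty,S_\nu,S'_\infty,S'_\nu$ dies in $W$ exactly when it is one of the two defining subgroups of $F_k$. So the type is determined by whether $\overline{S_\nu}\le Y$. It is also determined by whether $\overline{S'_\nu}\le Y$.

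All of this applies to every $\overline\Gamma$-conjugate of $Y$. Since $S_\nu$ is central in $S$, conjugation by $S$ preserves the type. Since $S'_\nu$ is central in $S'$, so does conjugation by $S'$. Hence $\overline{F_k}$ lies in the intersection $Y_0$ of all conjugates of $Y$.

By Step 2, $\overline\Gamma/Y_0$ is nilpotent, hence a $p$-group. But $W$ is a section of it, which is a contradiction.

**Step 4: $\Gamma$ is virtually simple.**

Let $N_1,N_2$ be the normal closures of $F_1,F_2$ in $\Gamma_0$. Both have finite index by (NST). By Step 1, $[N_1,N_2]$ dies in every finite quotient of $\Gamma$.

If $[N_1,N_2]$ were trivial, then $N_1\cap N_2$ would be abelian of finite index. This is impossible in an infinite group with property (T). So the finite residual is non-trivial. By (NST) it is simple of finite index.

**Step 5: if $\pi$ is not degenerate, then $K=[K,\Gamma]$.**

The group $K$ is the normal closure of $[S,S']$. The commutator map $S\times S'\to K/[K,\Gamma]$ is a homomorphism in each variable, and its values generate the target. Since $S$ has exponent $p$, the target is an $\mathbb F_p$-vector space. Suppose it is non-zero. Then there is a non-zero biadditive map
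$$\beta:S^{\rm ab}\times {S'}^{\rm ab}\to\mathbb F_p$$
vanishing on each $S_t\times S'_{\pi(t)}$.

Identify $S^{\rm ab}$ with $\mathbb F_q^{\delta+1}$ as follows. For odd $q$, send $(x,y,z)$ to $(x,y)$. For even $q$, send it to $(x,\sqrt{z+xy},y)$. For $t\in\Omega$, the subgroup $S_t$ becomes the line spanned by $\mathbf v(t)=(1,t)$, respectively $\mathbf v(t)=(1,\sqrt t,t)$.

The field automorphisms form an $\mathbb F_q$-basis of the space of additive maps $\mathbb F_q\to\mathbb F_q$. So we can write
$$\beta(\mathbf v,\mathbf w)=\sum_{\sigma,\tau\in\operatorname{Aut}\mathbb F_q}B_{\sigma,\tau}(\sigma\mathbf v,\tau\mathbf w)$$
with $\mathbb F_q$-bilinear forms $B_{\sigma,\tau}$, not all zero. We have $\beta(\lambda\mathbf v(t),\mu\mathbf v(\pi t))=0$ for all $\lambda$ and $\mu$. Linear independence of the automorphisms gives
$$B_{\sigma,\tau}\big(\sigma\mathbf v(t),\tau\mathbf v(\pi t)\big)=0\qquad\text{for all }\sigma,\tau\text{ and }t\in\Omega.$$
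For even $q$ the square root is itself a field automorphism. So any non-zero $B_{\sigma,\tau}$ shows that $\pi$ is degenerate. This proves Step 5.

If $K=[K,\Gamma]$, then $K$ dies in every nilpotent quotient of $\Gamma$. By Step 3 it dies in every finite quotient. Since $K$ has finite index, it is the finite residual, and it is simple by (NST). ∎

## 5. When $G$ is infinite

We now verify the hypothesis on $G$ in Theorem 4.2. The arguments are by contradiction, and we first record what follows if $G$ is finite.

Let $M=H_e/N$, and let $U\le M$ be the kernel of $G\to L$. The element $c$ normalizes $M$. Since $\Lambda/N=\langle G,c\rangle$ is faithful and vertex-transitive on $\mathcal T$,
$$\text{a subgroup of $M$ normalized by $G$ and by $c$ is trivial.}\tag{3}$$

### 5.1 The structure of a finite stabilizer

The next lemma is of a well-known kind; compare [BM1, §3.3].

**Lemma 5.1.** *Suppose that $L=\operatorname{Alt}(q)$ and $G$ is finite. Then $U\cap cUc=1$, and $G=B\times U$ with $B\cong\operatorname{Alt}(q)$. Moreover $U$ is trivial or isomorphic to $\operatorname{Alt}(q-1)$, and $U\le c(B\cap M)c$.*

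*Proof.* For a finite group $Y$, let $Y^*$ be the smallest normal subgroup such that all composition factors of $Y/Y^*$ are isomorphic to $\operatorname{Alt}(q-1)$. Since $M/U\cong\operatorname{Alt}(q-1)$, we have $M^*=U^*$. This subgroup is trivial by (3). So all composition factors of $M$ are isomorphic to $\operatorname{Alt}(q-1)$.

In particular $Z(U)=1$, and the socles of $M$ and $U$ are generated by their respective simple subnormal subgroups. If $\operatorname{soc}M\le U$, then $\operatorname{soc}M=\operatorname{soc}U$, contrary to (3). So some minimal normal subgroup of $M$ meets $U$ trivially, and therefore centralizes $U$.

Thus $B=C_G(U)$ is normal in $G$ and is not contained in $U$. Since $G/U$ is simple and $Z(U)=1$, we get $G=B\times U$ with $B\cong\operatorname{Alt}(q)$.

The subgroup $U\cap cUc$ is normalized by $M$, $B$ and $c$, so it is trivial by (3). Hence $U$ embeds as a normal subgroup of $M/cUc\cong\operatorname{Alt}(q-1)$.

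If $U\ne1$, then $M=(B\cap M)\times U$ has exactly two minimal normal subgroups, namely these two factors. As $cUc\ne U$, conjugation by $c$ interchanges them. ∎

**Proposition 5.2.** *If $q\ge7$ is prime and $\pi=(0\ 1)$, then $L=\operatorname{Alt}(q)$ and $G$ is infinite.*

*Proof.* Let $a_k\in A$ be translation by $k$, and let $a'_k=\pi a_k\pi\in A'$. The group $L$ is primitive, having prime degree. It contains the 3-cycle $a'_{-1}a_1=(0\ \,1)(-1\ \,0)$. So $L=\operatorname{Alt}(q)$ by Jordan's theorem.

Take $o=2$ and $x=a'_{-2}a_2\in H$. On $\Omega$, the element $x$ acts as $(0\ \,1)(-2\ \,{-1})$, so $x^2$ acts trivially. Since $x=u'_{2,4}u_{4,2}$, relation (1) gives $xc=cx^{-1}$. Thus the image of $x^2$ in $G$ lies in $U\cap cUc$.

On the other hand, the four factors of $x^2$ move the letter $-2$ along the path
$$-2\mapsto0\mapsto-1\mapsto1\mapsto-2.$$
By (1), $x^2c_{-2}=c_{-2}\,y$, where
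$$y=u_{-2,1}\,u'_{1,-1}\,u_{-1,0}\,u'_{0,-2}=a_{-3}\,a'_1\,a_{-1}\,a'_3.$$
The factors of $y$ move $0$ along $0\mapsto4\mapsto3\mapsto4\mapsto1$. So $x^2$ takes the two-letter word $(-2,0)$ to $(-2,1)$.

Therefore $U\cap cUc\ne1$, and $G$ is infinite by Lemma 5.1. ∎

### 5.2 A factorization

**Lemma 5.3.** *Suppose that $G$ is finite. Then $G$ embeds in a finite group $Q$ which has automorphisms $\rho$ and $g\mapsto cgc$, the latter extending the action of $c$ on $M$, such that*
$$Q=G\,\rho(G)=\langle G,cGc\rangle,\qquad |Q|=|G|^2/q.$$

*Proof.* Define $\rho$ on the generators of $\Lambda$ by
$$\rho(u)=u^{-1}\ \ (u\in A),\qquad\rho(u')=c\,{u'}^{-1}c\ \ (u'\in A'),\qquad\rho(c_t)=u_{ot}\,c_t\,u_{to}.$$
Using (1) and the commutativity of $A$ and of $A'$, we find
$$\rho(c_s)\rho(u_{st})\rho(c_t)=u_{os}c_s\,c_tu_{to}=c\,u'_{os}u'_{to}\,c=c\,u'_{ts}\,c=\rho(u'_{st}).$$
So $\rho$ is an endomorphism of $\Lambda$. It fixes $c$, satisfies $\rho^2=1$, and preserves $\Lambda^+$.

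Put $V=\rho(H)=\langle A,\,cA'c\rangle$. The group $A$ acts regularly on the edges at one end of $e$, and $cA'c$ acts regularly on the edges at the other end. Hence $V$ acts simply transitively on the edges of $\mathcal T$. This gives
$$\Lambda^+=H_eV,\qquad V\cap H_e=1,\qquad V\cap N=1.$$
Applying $\rho$ to the last equality gives $H\cap\rho(N)=1$.

Let $Q=\Lambda^+/N\rho(N)$. Both $\rho$ and conjugation by $c$ act on $Q$. Since $H\cap N\rho(N)=N$, the group $G$ embeds in $Q$. The two descriptions of $Q$ follow from $\Lambda^+=HV=\langle H,cHc\rangle$. Finally,
$$|Q|=[\Lambda^+:NV]\,[NV:N\rho(N)]=[H_e:N]\,[V:\rho(N)]=\frac{|G|}{q}\cdot|G|.\qquad∎$$

**Proposition 5.4.** *If $q\ge7$ and $L=\operatorname{Alt}(q)$, then $G$ is infinite.*

*Proof.* Suppose $G$ is finite, and use the notation of Lemmas 5.1 and 5.3. Since $U\le cBc$, the group $Q$ is generated by $B$ and $cBc$. Hence $Q$ is perfect, and
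$$\text{every non-trivial quotient of $Q$ contains a copy of }\operatorname{Alt}(q).\tag{4}$$

*Every simple quotient $T$ of $Q$ is isomorphic to $\operatorname{Alt}(q)$.* Suppose not. Then neither $B$ nor $cBc$ dies in $T$, so $G=B\times U$ embeds in $T$. Composing the quotient map with $\rho$ shows that $\rho(G)$ embeds too. Thus $T$ is a product of two proper subgroups isomorphic to $G$. But $G$ is $\operatorname{Alt}(q)$ or $\operatorname{Alt}(q)\times\operatorname{Alt}(q-1)$, which contradicts (F).

Choose a prime $r\ge5$ with $q/2<r<q$. Put $m=1$ if $U=1$, and $m=2$ otherwise. Then $|G|\le|\operatorname{Alt}(q)|^m$ and the $r$-part of $|G|$ is $r^m$. So the $r$-part of $|Q|$ is $r^{2m}\le r^4$.

Let $Q_1=Q/O_{r'}(Q)$. Write $F^*(Q_1)=RC$, where $R=O_r(Q_1)$ and $C$ is the product of the components of $Q_1$.

The simple quotient of each component has order divisible by $r$, since otherwise the component would be a subnormal $r'$-subgroup. So there are at most four components. By (4), $Q_1$ normalizes each of them. By (4) and the solvability of outer automorphism groups, $Q_1$ acts on each by inner automorphisms. Thus $Q_1=C\cdot C_{Q_1}(C)$.

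Suppose $Q_1$ acts non-trivially on the Frattini quotient of $R$. By (4), the induced group contains $\operatorname{Alt}(q)$. Then $r$ divides $|Q_1/R|$, so $|R|\le r^3$ and $\operatorname{Alt}(q)$ embeds in $\mathrm{GL}_3(r)$. This is impossible: $\operatorname{Alt}(6)$ contains the Frobenius group $3^2{:}4$, whose faithful representations in characteristic $r\ne3$ have dimension at least 4.

So $Q_1$ induces an $r$-group of automorphisms on $R$. Being perfect, it centralizes $R$. Therefore
$$C_{Q_1}(C)=C_{Q_1}(F^*(Q_1))=Z(F^*(Q_1))$$
is abelian, and perfectness gives $Q_1=C$.

It follows that $Q_1$ is a perfect central extension of some power $\operatorname{Alt}(q)^k$ by an $r$-group. The Schur multiplier of $\operatorname{Alt}(q)$ has order dividing 6, so $Q_1\cong\operatorname{Alt}(q)^k$. Comparing $r$-parts gives $k=2m$. Hence
$$|Q|\ge|\operatorname{Alt}(q)|^{2m}\ge|G|^2,$$
contradicting $|Q|=|G|^2/q$. ∎

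**Proposition 5.5.** *If $q\ge7$ is prime, $q\neq11$ and $A\ne A'$, then $G$ is infinite.*

*Proof.* Suppose $G$ is finite. An automorphism of $\mathcal T$ of order $q$ cannot fix an edge pointwise. Indeed, if it fixes a vertex and one neighbour, it fixes the other $q-1$ neighbours, and so by induction it is trivial. Thus $q\nmid|M|$, and $q$ divides each of $|G|$ and $|Q|$ exactly once.

Both $G$ and $Q$ are generated by elements of order $q$. In either group, a normal subgroup of order divisible by $q$ contains all these elements. So $O_{q'}(G)$ and $R:=O_{q'}(Q)$ are the unique maximal normal subgroups of $G$ and $Q$.

The orbits of $O_{q'}(G)$ on $\Omega$ have equal size, and that size is prime to $q$. Hence $O_{q'}(G)=U$. So $L$ is simple, and it is non-abelian because $A\ne A'$.

Let $X$ be the image of $G$ in the simple group $T=Q/R$. It is non-trivial, so it has $L$ as a quotient. Since $R$ is characteristic, $T=X\rho(X)$.

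Suppose $X\ne T$. Then $X$ is one of the groups in (F). It is generated by elements of odd order, so it is not $\mathrm{Sp}_2(\ell^2).2$. The other groups in (F) are simple, so $X\cong L$ has a subgroup of prime index $q$. By (G) this forces $q\in\{5,11\}$, which is excluded.

So $X=T$, which means $R\cap G=U$. Then $U=R\cap M$ is normalized by $c$, so $U=1$ by (3). We conclude that $G\cong L$ is simple, that $G$ and $\rho(G)$ are complements to $R$ in $Q$, and that $|R|=|G|/q>1$. The group $Q$ is perfect, since its only simple quotient is non-abelian.

Let $R/R_1$ be a chief factor of $Q$.

*Suppose $R/R_1$ is non-abelian*, say $T_1^k$ with $T_1$ simple. The group $G$ permutes the $k$ factors transitively.

* If $k>1$, this action is faithful, so $k\ge q$. Then $2^q$ divides $|R|$, which divides $q!$. This is false.
* If $k=1$, then $G$ acts trivially on $T_1$, because $\operatorname{Out}(T_1)$ is solvable and $q\nmid|T_1|$. Then $Q/R_1\cong T_1\times G$ has two maximal normal subgroups, a contradiction.

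*So $R/R_1$ is abelian*, of order $r^k$ for a prime $r\ne q$. The subgroup $R_1\rho(G)$ has index $r^k$ in $Q=G\rho(G)$. Hence its intersection with $G$ has index $r^k$ in $G$. Since $G$ also has a subgroup of index $q$, (G) gives $G\cong\mathrm{PSL}_2(7)$, $q=7$ and $r^k=8$.

Now $|R|=24$ and $|R_1|=3$. As $Q$ is perfect, $R_1$ is central. So $R=R_1\times R_2$ with $R_2$ characteristic in $R$. Then $R/R_2$ is a chief factor of $Q$ of order 3. The previous paragraph, applied to $R/R_2$, says its order is 8. This is the final contradiction. ∎

## 6. Proofs of the main results

**Proof of Theorem C.** Combine Proposition 5.4, Theorem 4.2 and Lemma 4.1. ∎

**Proof of Theorem B.** Part (1) follows from Proposition 5.2, Theorem 4.2 and Lemma 4.1.

For part (2), we may assume $\pi$ is normalized. If $A'=A$, then $\pi|_{\mathbb F_q}$ lies in the normalizer $\mathrm{AGL}_1(q)$ of $A$. In that case $\pi$ is equivalent to the identity or to $(\infty\ \nu)$.

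Otherwise $G$ is infinite by Proposition 5.5, and $\pi$ is non-degenerate by Lemma 4.1. The group $L$ is primitive because its degree is prime. So Theorem 4.2 applies. ∎

**Proof of Theorem A.** By Section 2, we may take $\pi$ normalized, with $f=\pi|_{\mathbb F_q}$ uniformly random. By Proposition 5.4 and Theorem 4.2, $K_\pi$ is simple unless one of the following three events occurs.

*(i) $L$ is imprimitive.* A block system for $L$ is the coset partition of an additive subgroup of $\mathbb F_q$, of some order $d$ with $1<d<q$. Moreover $f$ maps it to another coset partition. There are at most $q^h$ additive subgroups.

Put $n=q/d$. The number of partitions of $\mathbb F_q$ into blocks of size $d$ is
$$\prod_{i=2}^{n}\binom{id-1}{d-1}\ \ge\ 2^{(d-1)(n-1)}\ \ge\ 2^{q/4}.$$
The image of a fixed partition under $f$ is uniformly distributed among these. So event (i) has probability at most $q^{2h}2^{-q/4}$.

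*(ii) $L$ is primitive and $L\ne\operatorname{Alt}(q)$.* Fix a representative $L_0$ of the conjugacy class of $L$. At most $q|L_0|^h$ permutations $g$ satisfy $gAg^{-1}\le L_0$, since $A$ has $h$ generators and is its own centralizer.

If $gLg^{-1}=L_0$, then both $g$ and $gf^{-1}$ have this property, and together they determine $f$. By (P), event (ii) occurs for at most
$$q^{c_0h}\cdot q^2\big(50q^{\sqrt q}\big)^{2h}=\exp\!\big(O(\sqrt q\,\log^2q)\big)$$
permutations $f$.

*(iii) $\pi$ is degenerate.* There are at most $h^2q^9$ choices of $(\sigma,\tau,\Phi)$. For each choice, $\Phi(\sigma(t),Y)$ is the zero polynomial for at most two values of $t$. For every other $t$ there are at most two possible values of $f(t)$. So event (iii) occurs for at most $h^2q^{11}2^q$ permutations $f$.

Divide the last two counts by $q!$ and use $h\le\log_2q$. The total probability is then at most $2^{-q/5}$ for large $q$. ∎

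It remains to distinguish the groups.

**Proposition 6.1.** *The groups $K_\pi$ over $\mathbb F_q$ and $K_{\tilde\pi}$ over $\mathbb F_{\tilde q}$ are quasi-isometric if and only if $q=\tilde q$ and $\pi$ is equivalent to $\tilde\pi$.*

*Proof.* Equivalent permutations give isomorphic groups. Conversely, a quasi-isometry of the groups gives a quasi-isometry $X_\pi\to X_{\tilde\pi}$. Quasi-isometric thick irreducible Euclidean buildings of dimension two are isometric after rescaling [KW, Theorem III].

Such an isometry is simplicial. Indeed, the 1-skeleton is the set of non-manifold points, and the vertices are its branch points. Counting triangles on edges shows that $q=\tilde q$ and that long edges go to long edges. After composing with an element of $\Gamma_{\tilde\pi}$, we may assume that the base edge $vv'$ goes to the base edge.

At each end of this edge we obtain an automorphism of $\mathscr P(q)$ fixing the point $1\in S$. For $q\ge5$, every automorphism of $\mathscr P(q)$ is induced by an automorphism of $W(q)$ fixing the point of derivation [GJS]. So these two automorphisms permute the lines $S_t$ through $1$ by elements $\alpha,\beta\in\mathrm{P\Gamma L}_2(q)$.

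The triangle $vv'w_t$ corresponds to the line $S_t$ at $v$ and to the line $S'_{\pi(t)}$ at $v'$. Hence $\tilde\pi\alpha=\beta\pi$ if the ends are preserved, and $\tilde\pi^{-1}\alpha=\beta\pi$ if they are exchanged. ∎

**Proof of Corollary D.** By Section 2, each $K_\pi$ is torsion-free, has property (T), and is the fundamental group of a non-positively curved complex with $q^6(q+2)$ triangles. The first assertion follows from Theorem B(1) and Proposition 6.1.

An equivalence class of permutations has at most $2h^2(q^3-q)^2$ elements. By Theorem A and Proposition 6.1, for large $q$ the simple groups $K_\pi$ represent at least
$$\big(1-2^{-q/5}\big)\,\frac{(q+2)!}{2h^2(q^3-q)^2}\ \ge\ (q-5)!$$
quasi-isometry classes. ∎
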